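\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\title{Frobenius powers and local positivity\\ of adjoint line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Broustet's theorem that three classes of adjoint
divisors on threefolds have Seshadri constant at least $1$ at a very general
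point. The new tool is a differentiation lemma in characteristic $p$ in which no
order of vanishing is lost. It lowers the volume threshold in the theorem from
$27$ to $6$. It also improves the bound $1/n$ of Ein, Küchle and Lazarsfeld to
$(n!)^{-1/n}$.
\end{abstract}

\section{Introduction}

Let $L$ be a nef divisor on a complex projective variety $X$. To a smooth point
$x$ of $X$, Demailly \cite{Dem} attaches the Seshadri constant
\[
  \eps(L;x)=\inf_{x\in C\subset X}\frac{L\cdot C}{\mult_xC},
\]
where $C$ runs over the integral curves through $x$. We write $\eps(L;1)$ for its
value at a very general point. This value is expected to have a lower bound
independent of the dimension.

\begin{conjecture}[{\cite[Conjecture 5.2.4]{Laz}}]\label{conj}
Every nef and big Cartier divisor $L$ satisfies $\eps(L;1)\geqslant1$.
\end{conjecture}

Ein and Lazarsfeld \cite{EL} settled the case of surfaces. In dimension $n$, Ein,
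Küchle and Lazarsfeld \cite{EKL} proved that $\eps(L;1)\geqslant 1/n$, and
Nakamaye \cite{Nak} obtained $1/2$ for ample divisors on threefolds. Broustet
reached the conjectured value for three classes of divisors on threefolds. We give
a simpler proof of his theorem, in the following stronger form.

\begin{theorem}[{cf.\ Broustet, \cite[Théorème 1.4]{Bro}}]\label{main}
Let $L$ be a nef and big divisor on a projective threefold $X$.
\begin{enumerate}
\item If $X$ is smooth and $-K_X$ is nef, then $\eps(L;1)\geqslant1$.
\item If $X$ has canonical singularities, $K_X$ is nef, and at least one of $L$
and $K_X+L$ is Cartier, then $\eps(K_X+L;1)\geqslant1$.
\item If $X$ is smooth and $A=L-K_X$ is nef with $A^3\geqslant6$, then
$\eps(L;1)\geqslant1$.
\end{enumerate}
\end{theorem}

In \cite{Bro}, the divisors $L$ and $A$ of points 1 and 3 are ample. Point 3 there
requires $A^3>27$, or $A^3\geqslant27$ if $X$ is not uniruled. Point 2 there does
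not specify which divisor is Cartier, so we treat both readings (see
Remark~\ref{cartier}). The results of \cite{Bro} on Fano varieties of higher
dimension and its non-vanishing theorem are neither used nor reproved here.

The main new step works in every dimension and does not involve $K_X$.

\begin{theorem}\label{volume}
Let $M$ be a nef $\Q$-Cartier divisor on a projective variety $X$ of dimension
$n\geqslant1$, let $U\subset X$ be a dense open subset, and let $\alpha>0$. Assume
that $\eps(M|_Y;1)\geqslant\alpha$ for every subvariety $Y$ meeting $U$ with
$0<\dim Y<n$, and that
\[
  M^n\geqslant n!\,\alpha^n .
\]
Then $\eps(M;1)\geqslant\alpha$.
\end{theorem}

\begin{corollary}\label{cor}
Let $L$ be a nef and big Cartier divisor on a projective variety of dimension
$n\geqslant1$.
\begin{enumerate}
\item We have $\eps(L;1)\geqslant(n!)^{-1/n}$.
\item If $n=3$ and $M$ is a $\Q$-Cartier divisor with $M-L$ nef and
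$M^3\geqslant6$, then $\eps(M;1)\geqslant1$.
\end{enumerate}
\end{corollary}

The first bound is about $0.55$ for $n=3$ and is asymptotic to $e/n$. The second
proves Conjecture~\ref{conj} on every threefold as soon as $L^3\geqslant6$.

The earlier proofs of Broustet's theorem proceed mainly by finding a section of
the adjoint divisor. The original one uses Mori contractions and the structure of
threefolds with $-K_X$ nef for point 1. For point 3 it uses log canonical centres,
subadjunction, non-vanishing on klt surface pairs and the cone theorem. Broustet
and Höring \cite{BH} shortened point 1 by a Riemann--Roch identity, together with
a theorem of Chen and Hacon \cite{CH} that rests on the Fourier--Mukai transform.
They also treated non-uniruled threefolds through a twisted form of Miyaoka's
inequality. Höring \cite[Theorems 1.5 and 1.6]{Hor} then removed the volume
hypothesis from point 3 altogether, by a much longer argument that involves
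foliations and positivity of direct images.

With Corollary~\ref{cor}, a section is needed only when $K_X$ is nef or when
$K_X\cdot L^2<0$. In the first case we repeat a short computation of Kawamata
\cite{Kaw00}, as all the proofs above do in some form. This is the only place
where Miyaoka's inequality enters. In the second case we keep the identity of
\cite{BH}, and replace the theorem of Chen and Hacon by a few lines on vector
bundles over a curve. None of the other tools listed above is needed.

The proof of Theorem~\ref{volume} takes two ideas from \cite{EKL}: forming chains
of curves of small Seshadri quotient, and differentiating sections with respect to
the marked point (see also \cite{HK,Nak}). In characteristic zero each derivative
lowers the order of vanishing, and this leads to the constant $n^n$ in place of
$n!$. We reduce modulo $p$ and impose vanishing along the Frobenius power
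$\fm_x^{[p]}$ of the maximal ideal. This ideal is stable under derivations, so the
condition passes unchanged along a chain. Frobenius powers were brought into the
study of Seshadri constants by Musta\c{t}\u{a} and Schwede \cite{MS}.
Characteristic $p$ also gives an \emph{upper} bound for a Seshadri constant in the
recent work surveyed in \cite{CP}.

\section{The setting}

Varieties are irreducible and reduced. They are complex, except in
Lemma~\ref{frob} and in the step where that lemma is applied. Nef divisors are
understood to be $\Q$-Cartier.

\subsection{Divisors}\label{divisors}

We use the following standard facts, for which we refer to \cite{Laz,KM}.

If $L$ is nef and big, Kodaira's lemma gives $L\sim_\Q H+E$ with $H$ an ample and
$E$ an effective $\Q$-divisor. So $L$ is big on every subvariety not contained in
$\Supp E$. On a threefold, a nef divisor $N$ satisfies
$N\cdot L^2\geqslant N\cdot L\cdot H\geqslant N\cdot H^2$. By the Hodge index
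theorem it follows that
\begin{equation}\label{positive}
  N\cdot L^2>0\quad\text{unless } N\equiv0 .
\end{equation}
We also have the Khovanskii--Teissier inequality
\begin{equation}\label{KT}
  (N\cdot L^2)^3\geqslant N^3\,(L^3)^2 .
\end{equation}

The Kawamata--Viehweg theorem says that $H^i(X,D)=0$ for $i>0$ when $X$ is
projective with canonical singularities, $D$ is Cartier and $D-K_X$ is nef and
big. On a smooth projective threefold, the Riemann--Roch formula is
\begin{equation}\label{RR}
  \chi(D)=\tfrac1{12}D\cdot(D-K_X)\cdot(2D-K_X)+\tfrac1{12}D\cdot c_2(X)
  +\chi(\cO_X).
\end{equation}
Adding the formulas for $D$ and $-D$ gives
\begin{equation}\label{even}
  \chi(D)+\chi(-D)=2\chi(\cO_X)-\tfrac12K_X\cdot D^2 .
\end{equation}
In particular $K_X\cdot D^2$ is an even integer. By the projection formula on a
resolution, this last fact also holds for a Cartier divisor $D$ on a threefold
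with canonical singularities.

\subsection{Families of pointed curves}\label{families}

Let $M$ be nef. Then $\eps(M;x)\leqslant\eps(M;1)$ at every smooth point $x$
\cite[Proposition 1.4.14 and Example 5.1.11]{Laz}. The number $\eps(M;1)$ is
unchanged by birational pull-back.

A \emph{family of pointed curves} on a smooth projective variety $X$ consists of a
smooth variety $T$, a smooth morphism $g\colon T\to X$, and a closed subvariety
$Z\subset T\times X$ flat over $T$. We require each fibre $C_t$ to be an integral
curve through $g(t)$, with $m=\mult_{g(t)}C_t$ independent of $t$.

If $\eps(M;1)<\alpha$, there is such a family whose degree $d=M\cdot C_t$
satisfies $d/m<\alpha$ (see \cite[\S3]{EKL}). Indeed, the pointed curves with
quotient less than $\alpha$ form countably many algebraic families. The marked
points of one of them dominate $X$, and we shrink its base. If $M$ is big, then
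$d>0$ by Kodaira's lemma.

\section{Effective non-vanishing}

This section provides a non-zero section in the two cases where we need one.

\subsection{Nef canonical divisor}

A projective threefold with canonical singularities has a crepant projective
birational model with terminal singularities \cite[Theorem 6.23]{KM}. On a
terminal threefold $X$, products with $c_2(X)$ are computed on a resolution of the
finitely many singular points, and \eqref{RR} holds for Cartier divisors. We use
two classical inequalities on such an $X$:
\begin{itemize}
\item $\chi(\cO_X)\geqslant-\frac1{24}K_X\cdot c_2(X)$
(\cite[\S2]{Kaw86}, \cite[\S10]{Reid});
\item if $K_X$ is nef, then $N\cdot c_2(X)\geqslant0$ for every nef divisor $N$
(Miyaoka, \cite[Theorem 1.1]{Miy}).
\end{itemize}

\begin{proposition}[{Kawamata, \cite[Proposition 4.1]{Kaw00}}]\label{minimal}
Let $X$ be a projective threefold with canonical singularities and $K_X$ nef. If
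$D$ is Cartier and $D-K_X$ is nef and big, then $H^0(X,D)\neq0$.
\end{proposition}

\begin{proof}
After a crepant pull-back we may assume that $X$ is terminal. The divisors $D$,
$D-K_X$ and $2D-K_X$ are nef and big. Vanishing, \eqref{RR} and the two
inequalities give
\[
  h^0(D)\geqslant\tfrac1{12}D\cdot(D-K_X)\cdot(2D-K_X)
  +\tfrac1{24}(2D-K_X)\cdot c_2(X)>0 .\qedhere
\]
\end{proof}

\subsection{Negative canonical degree}

The reduction of non-vanishing to the fibres of the Albanese map is due to Chen
and Hacon \cite{CH} and to Xie \cite{Xie}. Over a curve it has an elementary
proof.

\begin{lemma}\label{curve}
Let $f\colon X\to B$ be a fibration from a smooth projective variety onto a smooth
curve of positive genus, with general fibre $F$. Let $L$ be a divisor with $L-K_X$
nef and big. If $H^0(F,L|_F)\neq0$, then $H^0(X,L)\neq0$.
\end{lemma}

\begin{proof}
The vector bundle $\mathcal E=f_*\cO_X(L)$ has rank $r>0$. For every divisor $P$
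on $B$ with $\deg P\geqslant0$, the group $H^1(B,\mathcal E(P))$ injects into
$H^1(X,L+f^*P)=0$. Hence $h^0(\mathcal E(P))=h^0(\mathcal E)+r\deg P$.

Suppose that $h^0(\mathcal E)=0$ and fix $b\in B$. Then $\mathcal E(b)$ has $r$
independent sections. No non-zero section vanishes at a point $b'$, because
$h^0(\mathcal E(b-b'))=0$. So $\mathcal E(b)$ is trivial. As $B$ has positive
genus, this contradicts $H^1(B,\mathcal E(b))=0$.
\end{proof}

The fibration will come from the theorem of Castelnuovo and de Franchis
\cite[\S1]{Cat}: if a smooth projective variety carries two linearly independent
holomorphic $1$-forms with zero wedge product, then it fibres over a curve of
genus at least $2$. Such forms exist whenever
\begin{equation}\label{CdF}
  h^1(\cO_X)\geqslant h^2(\cO_X)+2 .
\end{equation}
Indeed, by Hodge symmetry, the map $H^0(\Omega^1_X)\to H^0(\Omega^2_X)$ given by
wedging with a non-zero $1$-form then has a kernel of dimension at least $2$.

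\begin{proposition}\label{negative}
Let $X$ be a smooth projective variety of dimension $n\in\{1,2,3\}$, and let $L$
be a divisor such that $L$ and $L-K_X$ are nef and big. If $n=3$, assume that
$K_X\cdot L^2<0$. Then $H^0(X,L)\neq0$.
\end{proposition}

\begin{proof}
We use induction on $n$. On a curve, $2h^0(L)=\deg L+\deg(L-K_X)>0$. For $n=2$ and
$n=3$ respectively, vanishing and Riemann--Roch give
\begin{align*}
  h^0(L)&=\tfrac12L\cdot(L-K_X)+\chi(\cO_X),\\
  h^0(L)&=h^0(K_X+L)-\tfrac12K_X\cdot L^2+2\chi(\cO_X).
\end{align*}
The second line is \eqref{even} combined with Serre duality; it is the identity of
Broustet and Höring \cite[\S4]{BH}. In both cases we are done if
$\chi(\cO_X)\geqslant0$.

Assume that $\chi(\cO_X)<0$. When $n=3$ we have $h^3(\cO_X)=h^0(K_X)=0$, since
$K_X\cdot L^2<0$. So \eqref{CdF} holds in both dimensions, and $X$ fibres over a
curve of genus at least $2$. A general fibre $F$ has $K_F=K_X|_F$, so the
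induction hypothesis applies to $L|_F$. We conclude by Lemma~\ref{curve}.
\end{proof}

\section{Seshadri constants}

We first recall how a section bounds the Seshadri constant on a threefold. We then
prove Theorem~\ref{volume}, and combine the two criteria.

\subsection{Reduction to surfaces}

The two lemmas below are known. We include their proofs.

\begin{lemma}[Ein and Lazarsfeld, \cite{EL}]\label{surface}
A nef and big Cartier divisor $L$ on a projective curve or surface satisfies
$\eps(L;1)\geqslant1$.
\end{lemma}

\begin{proof}
This is clear on a curve. A surface may be assumed smooth. If $\eps(L;1)<1$, there
is a family of pointed curves with $1\leqslant d\leqslant m-1$. By
\cite[Corollary 1.2]{EL}, integral curves on a smooth surface that move
non-trivially while keeping a point of multiplicity $m$ satisfy
$C_t^2\geqslant m(m-1)$. The Hodge index theorem then gives
$m(m-1)\leqslant L^2\,C_t^2\leqslant d^2\leqslant(m-1)^2$, which is impossible for
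$m\geqslant2$.
\end{proof}

\begin{lemma}[{cf.\ \cite[Lemme 4.11]{Bro}}]\label{section}
Let $L$ be a nef and big Cartier divisor on a normal projective threefold $X$. If
$H^0(X,L)\neq0$, then $\eps(L;1)\geqslant1$.
\end{lemma}

\begin{proof}
Take $D\in|L|$. Since $L^2\cdot D>0$, the divisor $L$ is big on some component $S$
of $D$. A very general point $x$ of $S$ is smooth on $X$ and lies on no other
component of $D$. Let $C$ be a curve through $x$. If $C\subset S$, then
$L\cdot C\geqslant\mult_xC$ by Lemma~\ref{surface}. Otherwise
$C\not\subset\Supp D$, and $L\cdot C=D\cdot C\geqslant\mult_xC$. Hence
$\eps(L;1)\geqslant\eps(L;x)\geqslant1$.
\end{proof}

\subsection{Divisors of large volume}

\subsubsection{A differentiation lemma}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically
closed field of characteristic $p>0$. For $x\in X$, let $\fm_x^{[p]}$ be the ideal
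generated by the $p$-th powers of the elements of $\fm_x$. It has colength $p^n$
and is contained in $\fm_x^p$. Fix a line bundle $N$ on $X$ and put
\[
  V=H^0(X,N),\qquad V_x=H^0\bigl(X,N\otimes\fm_x^{[p]}\bigr)\subset V .
\]

\begin{lemma}\label{frob}
Let $(T,g,Z)$ be a family of pointed curves on $X$ with $N\cdot C_t<pm$. Assume
that $Z\to X$ is smooth on a dense open subset of $Z$. Then $V_{g(t)}\subset V_y$
for general $(t,y)\in Z$.
\end{lemma}

\begin{proof}
Choose a dense affine open set $X_0\subset X$ with a trivialisation of $N$ and
étale coordinates $y_1,\dots,y_n$. Let $\partial_1,\dots,\partial_n$ be the
corresponding derivations. For $s\in V$ and $x\in X_0$, the value
$\partial^\beta s(x)$ is $\beta!$ times the Taylor coefficient of index $\beta$,
and $\beta!\neq0$ exactly when all $\beta_i<p$. Therefore
\begin{equation}\label{criterion}
  s\in V_x\iff\partial^\beta s(x)=0\ \text{ for \emph{all} }\beta\in\mathbb N^n .
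\end{equation}

Shrink $T$ so that it is affine and $g(T)\subset X_0$. We view elements of
$\cO(T)\otimes V$ as functions $F(t,y)$ on $T\times X_0$, with the $\partial_i$
acting on $y$. Put
\[
  \cK=\bigl\{F\in\cO(T)\otimes V \bigm|
  (\partial^\beta F)(t,g(t))=0\text{ for all }\beta\text{ and all }t\bigr\}.
\]
This is the kernel of a finite matrix with entries in $\cO(T)$. Shrink $T$ again
so that the matrix has constant rank. Then every element of $V_{g(t)}$ is of the
form $F(t,\cdot)$ with $F\in\cK$.

The module $\cK$ is stable under every vector field $\theta$ on $T$. Indeed,
applying $\theta$ to the identity $(\partial^\beta F)(t,g(t))=0$ gives
\[
  (\partial^\beta\theta F)(t,g(t))
  =-\sum_i\theta(y_i\circ g)\,(\partial_i\partial^\beta F)(t,g(t))=0 .
\]

Let $Z_0$ be the dense open subset of $Z\cap(T\times X_0)$ on which $Z\to X$ is
smooth. We show by induction on $|\beta|$ that $\partial^\beta F$ vanishes on
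$Z_0$ for every $F\in\cK$. By \eqref{criterion}, this proves the lemma.

The section $F(t,\cdot)$ vanishes to order at least $p$ at $g(t)$. Since
$N\cdot C_t<pm$, it vanishes on $C_t$. This is the case $\beta=0$.

Assume the claim for $\beta$, put $G=\partial^\beta F$, and let $z\in Z_0$. The
differential $dG_z$ vanishes on the tangent space of $Z$, because $G$ vanishes on
$Z_0$. It also vanishes in the directions of the factor $T$, because
$\theta G=\partial^\beta(\theta F)$ and $\theta F\in\cK$. As $Z\to X$ is smooth at
$z$, these two subspaces span the tangent space of $T\times X$. So $dG_z=0$, and
in particular $\partial_iG(z)=0$ for every $i$.
\end{proof}

\subsubsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{volume}]
After resolving singularities and shrinking $U$, we may assume that $X$ is smooth.
Suppose that $\eps(M;1)<\alpha$. As $M$ is big, there is a family of pointed
curves $(T,g,Z)$ with $0<d/m<\alpha$.

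The dominant morphism $Z\to X$ is smooth on a dense open set $Z_1\subset Z$.
Shrink $T$ so that $Z_1$ meets every fibre of $Z\to T$, and then shrink $U$ so
that $U\subset g(T)$. Put
\[
  \Gamma=\{(t,y)\in Z_1\mid g(t)\in U,\ y\in U\},\qquad
  a(t,y)=g(t),\qquad b(t,y)=y .
\]
The morphism $a\colon\Gamma\to U$ is flat, and $b\colon\Gamma\to U$ is smooth. If
$g(t)\in U$, then $C_t$ meets $U$, so $\Gamma$ contains a dense subset of
$\{t\}\times C_t$. Chains of $n$ curves are parametrised by the fibre product
\[
  W=\{(z_1,\dots,z_n)\in\Gamma^n\mid b(z_i)=a(z_{i+1})\text{ for }i<n\}.
\]
Let $e\colon W\to X\times X$ send a chain to its end points $(a(z_1),b(z_n))$.

\medskip\noindent\emph{Step 1: the image of $e$ is dense.}
Fix $x\in U$, and define constructible subsets of $U$ by $R_0=\{x\}$ and
$R_{i+1}=b(a^{-1}(R_i))$. It suffices to show that $R_n$ is dense in $X$.

Every $y\in R_i$ equals $g(t)$ for some $t$, and then
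$y\in C_t\subset\overline{R_{i+1}}$. In particular
$\overline{R_i}\subset\overline{R_{i+1}}$. Suppose that these two sets have the
same dimension $r<n$. An $r$-dimensional component $Y$ of $\overline{R_i}$ is then
a component of $\overline{R_{i+1}}$. A very general point $y$ of $Y$ lies in $R_i$
and on no other component of $\overline{R_{i+1}}$. So the corresponding curve
$C_t$ is contained in $Y$. It follows that $r>0$ and
$\eps(M|_Y;1)\leqslant d/m<\alpha$, contrary to the hypothesis. Hence $\dim R_i$
increases strictly until it reaches $n$.

\medskip\noindent\emph{Step 2: reduction modulo $p$.}
Fix an integer $\ell>0$ such that $\ell M$ is Cartier. The variety $X$, the line
bundle $\cO_X(\ell M)$, the family $(T,g,Z)$ and the open sets $U$ and $\Gamma$
are defined over a finitely generated subring $\Lambda$ of $\mathbb C$. By generic
flatness and constructibility \cite[\S\S8, 9, 11, 17]{EGA}, we may invert one
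element of $\Lambda$ so that $X$ is smooth and projective over $\Lambda$ and every
geometric fibre has the following properties:
\begin{itemize}
\item $X$ is a variety and $(T,g,Z)$ is a family of pointed curves on it, with the
same $d$ and $m$;
\item $a$ is flat, $b$ is smooth, and $e$ has dense image.
\end{itemize}
(For $m$, apply generic flatness to the normal cone of the graph of $g$ in $Z$.)
Every sufficiently large prime $p$ is a residue characteristic of $\Lambda$. We
work on a geometric fibre of characteristic $p$, keeping the same notation.

Let $k$ be the largest multiple of $\ell$ with $kd<pm$, and let $N=\cO_X(kM)$. By
Lemma~\ref{frob}, we have $V_{a(z)}\subset V_{b(z)}$ for all $z$ in a dense open
set $\Gamma'\subset\Gamma$. The $n$ projections $W\to\Gamma$ are flat, hence open.
So the chains with every $z_i$ in $\Gamma'$ form a dense open subset of $W$, whose
image under $e$ is dense and constructible. Composing the inclusions along such a
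chain, we obtain
\[
  V_x\subset V_y\qquad\text{for general }(x,y)\in X\times X .
\]
For general $x$, a section in $V_x$ therefore vanishes at a general point of $X$,
so it is zero. Thus $V$ injects into $N\otimes\cO_X/\fm_x^{[p]}$, and
$\dim V\leqslant p^n$.

By semicontinuity, $h^0(X,kM)\leqslant p^n$ also holds over $\mathbb C$. Now let
$p\to\infty$. We have $p/k\to d/m$, and $h^0(X,kM)\sim M^nk^n/n!$ because $M$ is
nef and big. Hence
\[
  M^n\leqslant n!\,(d/m)^n<n!\,\alpha^n,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Kodaira's lemma, $L$ is big on every subvariety $Y$ that meets a suitable dense
open set $U$. Point 1 follows from Theorem~\ref{volume} by induction on $n$, since
$L^n\geqslant1$ and $(n!)^{-1/n}$ decreases with $n$. For point 2,
Lemma~\ref{surface} gives $\eps(M|_Y;1)\geqslant\eps(L|_Y;1)\geqslant1$ for all
curves and surfaces $Y$ meeting $U$. So the theorem applies with $\alpha=1$.
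\end{proof}

\subsection{Threefolds}

\begin{proof}[Proof of Theorem~\ref{main}, point 1]
The divisor $L-K_X$ is nef and big. If $K_X\equiv0$, then $H^0(X,L)\neq0$ by
Proposition~\ref{minimal}. Otherwise $K_X\cdot L^2<0$ by \eqref{positive}, and
$H^0(X,L)\neq0$ by Proposition~\ref{negative}. In both cases Lemma~\ref{section}
gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, point 2]
Put $M=K_X+L$. If $M$ is numerically equivalent to a Cartier divisor, apply
Proposition~\ref{minimal} and Lemma~\ref{section} to that divisor. Otherwise $L$
is Cartier and $K_X\not\equiv0$. By \S\ref{divisors}, the number $K_X\cdot L^2$ is
then a positive even integer. So $M^3\geqslant L^3+3K_X\cdot L^2\geqslant7$, and
Corollary~\ref{cor} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, point 3]
If $L^3\geqslant6$, apply Corollary~\ref{cor} with $M=L$. Otherwise $A^3>L^3$, and
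\eqref{KT} gives $A\cdot L^2>L^3$. This means that $K_X\cdot L^2<0$, and we
conclude by Proposition~\ref{negative} and Lemma~\ref{section}.
\end{proof}

\begin{remark}\label{cartier}
Point 2 needs some Cartier hypothesis. A general hypersurface of degree $46$ in
$\mathbb P(4,5,6,7,23)$ is terminal, with $K_X$ ample and $K_X^3=1/420$ \cite{IF}.
For the Weil divisor $L=K_X$ we get $\eps(K_X+L;1)^3\leqslant8/420$.

When only $L$ is Cartier, $K_X+L$ may have no section. Let $(J,\Theta)$ be a
general principally polarised abelian threefold. Let $X=J/\pm1\subset\mathbb P^7$
be its Kummer variety, and let $L$ be a hyperplane section. Then $X$ is terminal
and $K_X\equiv0$. All sections of $2\Theta$ are even and the holomorphic $3$-form
on $J$ is odd, so $H^0(X,K_X+L)=0$. Thus the non-vanishing used for point 2 in
\cite{Bro}, and stated in \cite[Theorem 1.5]{Hor}, is not available under this
reading, although the bound on the Seshadri constant holds.
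\end{remark}

\begin{thebibliography}{Kaw00}

\bibitem[Bro09]{Bro} A.~Broustet, \emph{Non-annulation effective et positivité
locale des fibrés en droites amples adjoints}, Math. Ann. \textbf{343} (2009),
727--755; arXiv:0707.4140.

\bibitem[BH10]{BH} A.~Broustet and A.~Höring, \emph{Effective non-vanishing
conjectures for projective threefolds}, Adv. Geom. \textbf{10} (2010), 737--746;
arXiv:0811.3059.

\bibitem[CP26]{CP} J.~Cao and M.~P\u{a}un, \emph{Jet estimates and canonical
non-vanishing: a survey}, arXiv:2612.21064.

\bibitem[Cat91]{Cat} F.~Catanese, \emph{Moduli and classification of irregular
Kaehler manifolds (and algebraic varieties) with Albanese general type
fibrations}, Invent. Math. \textbf{104} (1991), 263--289.

\bibitem[CH02]{CH} J.~A.~Chen and C.~D.~Hacon, \emph{Linear series of irregular
varieties}, in Algebraic geometry in East Asia (Kyoto, 2001), World Scientific,
2002, 143--153.

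\bibitem[Dem92]{Dem} J.-P.~Demailly, \emph{Singular Hermitian metrics on positive
line bundles}, Lecture Notes in Math. \textbf{1507}, Springer, 1992, 87--104.

\bibitem[EKL95]{EKL} L.~Ein, O.~Küchle and R.~Lazarsfeld, \emph{Local positivity
of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[EL93]{EL} L.~Ein and R.~Lazarsfeld, \emph{Seshadri constants on smooth
surfaces}, Astérisque \textbf{218} (1993), 177--186.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{Éléments de géométrie algébrique IV},
parts 3 and 4, Publ. Math. IHÉS \textbf{28} (1966) and \textbf{32} (1967).

\bibitem[Hör12]{Hor} A.~Höring, \emph{On a conjecture of Beltrametti and Sommese},
J. Algebraic Geom. \textbf{21} (2012), 721--751. Statements are quoted from
arXiv:0912.1295.

\bibitem[HK03]{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional
foliations}, Math. Ann. \textbf{325} (2003), 287--297.

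\bibitem[IF00]{IF} A.~R.~Iano-Fletcher, \emph{Working with weighted complete
intersections}, in Explicit birational geometry of 3-folds, Cambridge Univ. Press,
2000, 101--173.

\bibitem[Kaw86]{Kaw86} Y.~Kawamata, \emph{On the plurigenera of minimal algebraic
3-folds with $K\equiv0$}, Math. Ann. \textbf{275} (1986), 539--546.

\bibitem[Kaw00]{Kaw00} Y.~Kawamata, \emph{On effective non-vanishing and
base-point-freeness}, Asian J. Math. \textbf{4} (2000), 173--181.

\bibitem[KM98]{KM} J.~Kollár and S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer, 2004.

\bibitem[Miy87]{Miy} Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of
a minimal variety}, Adv. Stud. Pure Math. \textbf{10} (1987), 449--476.

\bibitem[MS14]{MS} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of
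Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem[Nak05]{Nak} M.~Nakamaye, \emph{Seshadri constants at very general
points}, Trans. Amer. Math. Soc. \textbf{357} (2005), 3285--3297.

\bibitem[Rei87]{Reid} M.~Reid, \emph{Young person's guide to canonical
singularities}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 345--414.

\bibitem[Xie09]{Xie} Q.~Xie, \emph{A note on the effective non-vanishing
conjecture}, Proc. Amer. Math. Soc. \textbf{137} (2009), 61--63.

\end{thebibliography}
\end{document}
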